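# Cantor spectrum is generic for limit-periodic Schrödinger operators in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ and a generic limit-periodic potential $V$ on $\mathbb R^d$, we prove that the spectrum of $-\Delta+V$ is a Cantor set of zero Hausdorff dimension and is purely singular continuous. We also prove that arbitrarily small periodic perturbations of any periodic potential open gaps at any finitely many prescribed energies.

## 1. Introduction

Let $H_V=-\Delta+V$ on $L^2(\mathbb R^d)$. Let $\mathrm{LP}(\mathbb R^d)$ be the uniform closure of the real continuous periodic functions. It is a complete metric space. A *Cantor set* is a closed, possibly unbounded, nowhere dense set without isolated points.

**Previous results.** For $d=1$, Cantor spectrum is generic in $\mathrm{LP}$ (Moser [M], Avron–Simon [AS]). So is spectrum of zero measure (Avila [A] on $\mathbb Z$, Damanik–Fillman–Lukic [DFL] on $\mathbb R$).

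For $d\ge2$ most results point the other way. The spectrum contains a half-line for smooth periodic potentials (Parnovski [P]), for rapidly approximated limit-periodic potentials in the plane (Karpeshina–Lee [KL]), and for quasi-periodic trigonometric polynomials with typical frequencies (Karpeshina–Parnovski–Shterenberg [KPS]).

Damanik, Fillman and Gorodetski [DFG1] found the first examples in $\mathrm{LP}(\mathbb R^d)$ with Cantor spectrum. Their potentials have the separable form $\sum_jW(x_j)$, so the problem reduces to one dimension. The quasi-periodic lattice examples of Helffer–Liu–Qu–Zhou [HLQZ] are also separable. Separable potentials are nowhere dense, and the lack of tools for other potentials is noted in [DFG2, §6]. Recently Kachkovskiy, Parnovski and Shterenberg [KaPS] proved generic Cantor spectrum in a non-separable class: discontinuous monotone quasi-periodic potentials on $\mathbb Z^d$, in the perturbative localization regime.

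**New results.** We show that the one-dimensional picture holds generically in all dimensions, with no assumption of separability or large coupling.

**Theorem 1.** *Let $d\ge2$. For all $V$ in a dense $G_\delta$ subset of $\mathrm{LP}(\mathbb R^d)$, the spectrum of $H_V$ is a Cantor set of zero Hausdorff dimension and is purely singular continuous.*

**Theorem 2.** *Let $d\ge2$, let $V$ be continuous and $\Gamma$-periodic, and let $E_1,\dots,E_r\in\mathbb R$. There are continuous $W$ of arbitrarily small uniform norm, periodic under finite-index sublattices of $\Gamma$, such that $E_1,\dots,E_r\notin\sigma(H_{V+W})$.*

The proof of Theorem 1 also applies to the closure of the potentials periodic under sublattices of one fixed lattice.

**Method.** Opening a gap requires removing an entire Fermi surface. We prove by induction on $n$ that an $n$-dimensional orthant-shaped defect in an insulator can be made insulating.

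For the inductive step, we treat the quasimomentum in one direction as a parameter. The lower-dimensional cases supply insulating walls for every value of this parameter. The walls cut the medium into nearly independent wires. We then pair each right-moving mode with a left-moving one and couple the pairs by a weak modulation. An excess of right-moving modes would obstruct this pairing, but in an orthant it can be pushed to infinity.

The walls generalize Avila's concatenation of gapped potentials [A]. The modulation is modelled on the Peierls instability and on coupled-wire constructions [KML]. Pushing an excess to infinity is familiar from [BW]. We also use multiple-well estimates in the style of [HS], and a cluster-splitting argument related to [DE].

## 2. The inductive statement

Fix a continuous periodic $V$, a number $E_0$, and $\varepsilon\in(0,1)$. The set $\Sigma=\sigma(H_V)\cap(-\infty,E_0]$ is a finite union of compact intervals.

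Approximate $V$ within $\varepsilon/2$ by a function $V_0$ with the same periods that is constant on the cells of a dyadic subdivision of the period cell. Multiply the period lattice by a large power of $2$, and use linear coordinates in which the new lattice is $\mathbb Z^d$. The Laplacian remains the Euclidean one. Uniform continuity of the band functions gives:

**(M)** For every $E\in\Sigma$ and every character of $\mathbb Z^d$, the operator $H_{V_0}$ has a Bloch wave with that character and with energy in $[E-\varepsilon,E+\varepsilon]$.

A *pattern* is a real function $U$, constant on the cubes of a dyadic grid, with the following property for some integer $P$ and every $i$. We have $U(\cdot+Pe_i)=U$ where the $i$-th coordinate is at least $P$, and $U(\cdot-Pe_i)=U$ where it is less than $-P$. The *limit of $U$ in direction $i$* is the function, periodic in that direction, that equals $U$ where the $i$-th coordinate is large and positive.

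Split the coordinates in any way into three possibly empty groups $(x,z,y)$, with $x\in\mathbb R^n$. Fix integer periods for the $y$-coordinates. All potentials will have these periods. Supports and distances refer to $(x,z)$ only, with the maximum norm. Put
$$\mathcal O=\{x_1,\dots,x_n\ge0,\ z=0\}.$$

A *parameter* is a pair $\alpha=(E,\theta)$, where $E\in\Sigma$ and $\theta$ is a character of the lattice of $y$-periods. Let $A_U(\alpha)=-\Delta+U-E$ act on functions that are $\theta$-quasiperiodic in $y$ and square integrable in $(x,z)$.

We call $U$ *$\gamma$-gapped at $\alpha$ on $\Omega$* if $\|A_U(\alpha)u\|\ge\gamma\|u\|$ for all $u\in H^2$ supported in $\Omega$. If $\Omega$ is omitted it is the whole space, so "gapped" means invertible. "Gapped *off* $Z$" means gapped on $\{\operatorname{dist}(\cdot,Z)>r\}$ for some $r$.

We call $U'$ an *$\eta$-modification* of $U$ if $U'=U$ beyond a bounded distance from $\mathcal O$, and at every point
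$$|U'-U|\le\eta\quad\text{or}\quad|U'-V_0|\le\varepsilon+\eta .$$
An $\eta_1$-modification followed by an $\eta_2$-modification is an $(\eta_1+\eta_2)$-modification. Since $\eta$ is always arbitrary, we do not track such finite sums.

**Theorem 3.** *The following statement holds for $0\le n\le d$, for every splitting of coordinates and all $y$-periods.*

**(F$_n$)** *Let $S$ be a finite set of parameters, and let the pattern $U$ be gapped off $\mathcal O$ at each $\alpha\in S$. For every $\eta>0$, some pattern is an $\eta$-modification of $U$ and is gapped at each $\alpha\in S$.*

### Standard tools

Being gapped passes to limits of patterns and to Floquet fibres. It is stable under small changes of the potential and the parameter. We also use two elementary principles.

*Locality.* If $U$ is $\gamma$-gapped on every ball of radius $r$ meeting $\Omega$, with $r\ge C/\gamma$, then it is $\gamma/2$-gapped on $\Omega$. Indeed, a partition of unity $\sum\chi_j^2=1$ at scale $r$ satisfies $\sum\|[A,\chi_j]u\|^2\le Cr^{-2}(\|Au\|^2+\|u\|^2)$.

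*Truncation.* Let $U$ be $\gamma$-gapped off $\mathcal O$. Suppose $U+w$ is gapped, where $w$ is a uniform limit of patterns and $\|w\|_\infty<\min(\eta,\gamma/2)$. Cut $w$ off far from $\mathcal O$ and approximate it by a pattern. By locality, this gives a gapped $\eta$-modification of $U$.

This proves **(F$_0$)**. In that case each $A_U(\alpha)$ is Fredholm, so a small constant $w$ makes them all invertible.

We use the Combes–Thomas estimate and the following facts about solutions of $\Delta u=Qu$ with $Q$ bounded.

**(E)** Bounded solutions satisfy $\|\nabla u\|_\infty\le C\|u\|_\infty$. Orthonormal eigenfunctions with eigenvalues in a bounded interval satisfy $\sum_j|\phi_j|^2\le C$ pointwise.

**(U1)** (Three-ball inequality.) For fixed balls $B\subset B'$, a solution with $|u|\le1$ on $2B'$ satisfies $\sup_{B'}|u|\le C(\sup_B|u|)^c$.

**(U2)** (A weak form of [BK, Lemma 3.10].) Let $u$ be a bounded solution on $\mathbb R^d$ with $|u(p)|\ge\frac12\|u\|_\infty$. For fixed $r>0$,
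$$\sup_{B(p',r)}|u|\ge e^{-C(1+|p-p'|)^2}\|u\|_\infty .$$

Throughout, $\mathbb N=\{0,1,\dots\}$. The number $\ell$ is a large length, and the constants $c,C>0$ do not depend on it.

## 3. Five lemmas

Let $A_0$ be a $\gamma$-gapped operator of the above form, and let $L$ be a fixed multiple of $\ell$. For $b$ in a subset of $\mathbb Z^n$, let $Y_b$ be uniformly bounded potentials supported in sets $C_b$, called *cavities*. Assume that $C_b$ lies within $C\ell$ of $(Lb,0)$ and that distinct cavities are at least $\ell/2$ apart. Put
$$A_B=A_0+\sum_{b\in B}Y_b,\qquad A_b=A_{\{b\}}.$$

**Lemma 4 (wells).**

(a) *$A_b$ has at most $C\ell^d$ eigenvalues in $[-\gamma/2,\gamma/2]$.*

(b) *If $|B|$ is bounded by a fixed power of $\ell$, the eigenvalues of $A_B$ and of $\bigoplus_{b\in B}A_b$ in $[-\gamma/4,\gamma/4]$ agree up to $e^{-c\ell}$. The same holds for two one-cavity operators whose potentials coincide within $\ell/10$ of the cavity. The agreement includes multiplicities, and along a continuous path it matches the ordered eigenvalue branches.*

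(c) *There is $c_1>0$ with the following property. Suppose $e^{-c_1\ell}\le\rho\le\gamma/2$, and no $A_b$ with $b\in B$ has spectrum in $[-\rho,\rho]$. Here $B$ may be infinite. Then for $|\lambda|\le\rho/2$ we have $\|(A_B-\lambda)^{-1}\|\le C/\rho$, and*
$$\|1_X(A_B-\lambda)^{-1}1_{X'}\|\le e^{-c\operatorname{dist}(X,X')}\quad\text{if }\operatorname{dist}(X,X')\ge C\ell .$$

*Proof.* Let $G=(A_0-\lambda)^{-1}$ and $Y=\sum_BY_b$. An eigenfunction satisfies $\phi=-GY\phi$, so it decays exponentially away from the cavities. Together with (E), this gives (a).

For (b), cut off the eigenfunctions of either operator. This gives almost orthonormal approximate eigenfunctions of the other, with errors $e^{-c\ell}$. So the eigenvalue count of one operator in an interval is at most that of the other in the $e^{-c\ell}$-neighbourhood of the interval. There are polynomially many eigenvalues, so the two operators have a common gap of inverse polynomial width in $(-\gamma/2,-\gamma/3)$. Number the eigenvalues upward from this gap. The resulting matching is independent of the gap and locally constant along paths.

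For (c), consider $1+GY$ on $\bigoplus_BL^2(C_b)$. Its diagonal blocks have inverses $1-1_{C_b}(A_b-\lambda)^{-1}Y_b$, of norm at most $C/\rho$. Its other blocks have norm at most $e^{-c\ell|b-b'|}$. A Neumann series gives an inverse with blocks bounded by $C\rho^{-1}e^{-c\ell|b-b'|}$. Now use $(A_B-\lambda)^{-1}=G-GY(1+GY)^{-1}G$ and the Schur test. ∎

**Lemma 5 (splitting).** *There is a dyadic $h>0$, depending only on the bound for the potential, with the following property. Let $\phi,\psi$ be orthonormal eigenfunctions with eigenvalues in $[-1,1]$, and let $|\phi|^2+|\psi|^2$ attain its maximum $m^2$ in the grid cube $q$ of side $h$. After a unitary change of the basis $\phi,\psi$,*
$$\int_q(|\phi|^2-|\psi|^2)\ge m^2|q|/2 .$$
*Any smaller dyadic $h$ also works.*

*Proof.* Arrange that $\psi$ vanishes at the maximum point. Both gradients are at most $Cm$ by (E). ∎

The next lemma will rule out linear relations between quasimomenta.

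**Lemma 6 (second variation).** *Let $D\subset\mathbb R^d$ be a ball, and let $(\mu',\mu'')$ range over a compact set of pairs of distinct nonzero reals. There is a smaller concentric ball $D'$ with the following property.*

*Let $u_1,\dots,u_r$, with $r\le4$, solve $(-\Delta+\mu_j)u_j=0$ on $D$, where $\mu_j\in\{\mu',\mu''\}$ and $\|u_j\|_{L^2(D)}\le1$. Let $c_j\in[-4,4]$. Suppose that for every real continuous $W$ supported in $D'$ with $|W|\le1$, there are $\dot u_j$ satisfying*
$$(-\Delta+\mu_j)\dot u_j=-Wu_j,\qquad\|\dot u_j\|_{L^2(D)}\le1,\qquad\Big\|\sum_jc_j\operatorname{Re}\bar u_j\dot u_j\Big\|_{L^1(D)}\le\delta .$$
*Then for each $\mu\in\{\mu',\mu''\}$ the kernel*
$$K_\mu(p,p')=\sum_{j:\,\mu_j=\mu}c_j\operatorname{Re}\big(\overline{u_j(p)}\,u_j(p')\big)$$
*is bounded by $C\delta^c$ on $D'\times D'$.*

*Proof.* Use Euclidean coordinates centred at the centre of $D$. Solutions of the homogeneous equations extend holomorphically, with uniform bounds, to a complex ball of some fixed radius $4r_1$. Let $D'=B(0,r_1/10)$.

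Choose a real radial fundamental solution $\Phi_\mu(r)$ of $-\Delta+\mu$. For odd $d$, take $r^{2-d}$ times an even entire function. For even $d$, take the usual Bessel solution. It is an even meromorphic function plus a nonzero constant times $\mu^{(d-2)/2}\log r$ times the regular radial solution. In both cases the monodromy $\Psi_\mu(r)=\Phi_\mu(e^{i\pi}r)-\Phi_\mu(r)$ is a nonzero multiple of a radial solution
$$r^{\,\iota}\Big(1+\frac{\mu r^2}{2(2\iota+d)}+\cdots\Big),\qquad \iota=2-d\ \ (d\text{ odd}),\qquad\iota=0\ \ (d\text{ even}).$$

The function $\dot u_j+\Phi_{\mu_j}*(Wu_j)$ solves the homogeneous equation. Therefore
$$f(p):=\sum_jc_j\operatorname{Re}\bar u_j\dot u_j=g(p)-\int\sum_\mu\Phi_\mu(|p-p'|)K_\mu(p,p')W(p')\,dp',$$
where $g$ and $K_\mu(\cdot,p')$ are bounded and holomorphic on the complex ball. On the annulus $r_1\le|p|\le3r_1$ the function $f$ is uniformly Lipschitz, so $|f|\le C\delta^c$ there.

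Fix a unit vector $\omega$. Continue $\zeta\mapsto f(\zeta\omega)$ to the region $r_1\le|\zeta|\le3r_1$, $0\le\arg\zeta\le2\pi$, by replacing $|\zeta\omega-p'|$ with
$$\zeta\,\big(1-2\omega\cdot p'/\zeta+|p'|^2/\zeta^2\big)^{1/2}.$$
The continuation is bounded. By the two-constants theorem it is $O(\delta^c)$ when $\arg\zeta=\pi$ and $1.2r_1\le|\zeta|\le2.8r_1$. Subtract the actual value of $f$ at $p=-|\zeta|\omega$. The term $g$ cancels, and $\Phi_\mu$ is replaced by $\Psi_\mu$. Since $W$ is arbitrary and the integrand is Lipschitz in $p'$, we get
$$\Big|\sum_\mu\Psi_\mu(r)K_\mu(p'+r\omega,p')\Big|\le C\delta^c\qquad(p'\in D',\ |\omega|=1,\ 1.5r_1\le r\le2.5r_1).\tag{1}$$

Expand in spherical harmonics:
$$K_\mu(p'+r\omega,p')=\sum_mr^mj_{m,\mu}(r)Y_{m,\mu}(\omega),\qquad j_{m,\mu}(r)=1+\frac{\mu r^2}{2(2m+d)}+\cdots.$$
After normalizing the leading term of $\Psi_\mu j_{m,\mu}$, its next coefficient is
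$$\mu\,\frac{m+\iota+d}{(2m+d)(2\iota+d)}.$$
The fraction is nonzero for every $m$, and so is its limit as $m\to\infty$. Also $j_{m,\mu}\to1$ locally uniformly. Hence the two functions $\Psi_\mu j_{m,\mu}$ are linearly independent on $[1.5r_1,2.5r_1]$, and by compactness this is uniform in $m,\mu',\mu''$. So (1) gives $\|Y_{m,\mu}\|_{L^2}\le C\delta^c(1.5r_1)^{-m}$. Summing the series for $r\le r_1$ finishes the proof. ∎

In the next lemma, $t$ is one of the periodic coordinates, scaled to have period one, and $k$ is its quasimomentum. The symbol $\alpha$ denotes the rest of the parameter.

**Lemma 7 (a wire).** *Let $n\ge1$, and let the pattern $M$ be gapped at $(\alpha,\pi/2)$. There are a compactly supported $\eta$-modification $M'$ of $M$, again a pattern, and $c_0>0$ such that every $\lambda\in[-c_0,c_0]$ is an eigenvalue of $A_{M'}(\alpha,k)$ for some $k$ close to $\pi/2$. The eigenfunctions decay exponentially, uniformly in $\lambda$.*

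*Proof.* On a large cube, replace $M$ by $V_0$ plus a constant of modulus at most $\varepsilon$, chosen using (M). A cut-off Bloch wave shows that the new operator has a discrete eigenvalue $\lambda$ as close to $0$ as we wish at $k=\pi/2$. By Lemma 5 and first-order perturbation theory, finitely many small perturbations make it simple.

We claim that after a further small compactly supported perturbation $w$, the eigenvalue $\lambda(k,w)$ is not constant in $k$. Suppose otherwise. Take $k_1\ne k_2$ near $\pi/2$, with normalized quasiperiodic eigenfunctions $u_1,u_2$. Differentiating in $w$ gives $|u_1|^2=|u_2|^2$ for all small $w$.

Choose a small ball $D$ on which the potential minus $E+\lambda$ is a nonzero constant. Such a ball exists, because a constant potential has no $L^2$ eigenfunctions. Given $W$ supported in $D'$, add a multiple of a fixed bump supported outside $D$ so that the first variation of $\lambda$ vanishes. Lemma 6 then applies with $\delta=0$ and gives
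$$\operatorname{Re}\overline{u_1(p)}u_1(p')=\operatorname{Re}\overline{u_2(p)}u_2(p')\qquad(p,p'\in D').$$
By unique continuation this holds for all $p$. But $u_1,\bar u_1,u_2,\bar u_2$ have four distinct multipliers in $t$. So $u_1=0$ on $D'$, which is impossible.

Approximate $w$ by a step function. Finally, subtract on a very large cube a constant lying strictly between two values of $\lambda(\cdot,w)$. The branch then changes sign. The decay follows from the Combes–Thomas estimate for $M$. ∎

Recall that the *spectral flow* of a path of self-adjoint Fredholm operators is the net number of eigenvalues crossing $0$ upward.

**Lemma 8 (zero flow).** *Let $A$ be a Schrödinger operator with bounded potential, with noncompact coordinates $(t,z)$ and Bloch conditions in the others. Suppose $A$ is gapped off $\{t\ge0,\ z=0\}$ and agrees for large $t$ with a $t$-periodic operator $A_+$. Then the loop of Floquet fibres $A_+(k)$ has spectral flow zero.*

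*Proof.* Let $\gamma$ be the gap constant. Take a continuous nondecreasing $f$ equal to $0$ below $-\gamma/2$ and to $1$ above $\gamma/2$. Put $g=e^{2\pi if(A)}$ and $g_+=e^{2\pi if(A_+)}$.

Let $\Pi=1_{[-\gamma/2,\gamma/2]}(A)$. For increasingly slowly varying cutoffs $\chi$ supported in the gapped region,
$$\gamma\|\chi\Pi\|\le\|A\chi\Pi\|\le\tfrac\gamma2\|\chi\Pi\|+o(1).$$
So $g-1$ tends to zero in norm away from the half-line. Likewise $g_+-1$ tends to zero away from $\{z=0\}$. Both are locally compact. By finite propagation speed, both are norm limits of operators of bounded propagation that depend locally on the potential.

It follows that the compression of $g$ to $\{t\ge r\}$ is Fredholm, with index independent of $r$. The index is zero, because $\|[g,1_{t\ge r}]\|\to0$ as $r\to-\infty$. This compression differs from that of $g_+$ by a compact operator. The compression of $g_+$ is a Toeplitz operator. Up to sign, its index is the winding number of $\det g_+(k)$, which is the spectral flow. ∎

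## 4. Walls

Cut space along the hyperplanes $x_i=\ell,2\ell,\dots$ into *blocks* indexed by $q\in\mathbb N^n$. Thus $q_i=0$ corresponds to $x_i<\ell$. Given a set $\Theta$ of parameters, a *labelling* $\tau$ assigns to each block a subset of $\Theta$ with at most $n+1$ elements.

**Lemma 9.** *Assume (F$_0$), …, (F$_n$). Let the pattern $U$ be gapped off $\mathcal O$, uniformly on a compact set $\Theta$ of parameters, and let $\eta>0$. There are $\gamma>0$ and an integer $P$ such that, for every large multiple $\ell$ of $P$, each labelling $\tau$ determines an $\eta$-modification $U_\tau$ of $U$ with these properties.*

1. *$U_\tau=U$ beyond distance $P$ from $\mathcal O$. It is a step function whose grid and finite set of possible values are independent of $\ell$ and $\tau$.*
2. *Its value at a point depends only on the labels of blocks within distance $P$, by a rule that commutes with translation by $\ell e_i$ on $x_i\ge\ell$.*
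3. *In a block with label $T$, farther than $P$ from the other blocks, $U_\tau$ equals a pattern $M_T$ that is independent of $\ell$ and gapped on $T$.*
4. *If $\alpha$ belongs to every label, then $U_\tau$ is $\gamma$-gapped at $\alpha$.*

*Proof.* For $J\subset\{1,\dots,n\}$, let $U^J$ be the limit of $U$ in the directions of $J$. Consider an array $\mathbf T$ of labels indexed by $\{-,+\}^J$. It describes the blocks meeting along a face with normal directions $J$. We construct a pattern $M^J_{\mathbf T}$, called a *model*, such that:

- it is a modification of $U^J$, with $\mathcal O+\mathbb R^J$ in place of $\mathcal O$;
- it is $\gamma_{|J|}$-gapped at every parameter common to all labels of $\mathbf T$;
- for $i\in J$ and $\pm x_i$ large, it equals the limit in direction $i$ of the model for $J\setminus\{i\}$ and the $\pm$ half of $\mathbf T$.

We also arrange that only finitely many distinct models occur.

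Proceed by induction on $|J|$. The third condition prescribes the model wherever $\max_{i\in J}|x_i|$ is large. These prescriptions agree on overlaps, by the same condition for the earlier models. Fill the remaining region with $U^J$. Only finitely many patterns arise in this way.

Fix one of them. Let $\Theta'\subset\Theta$ be the compact set on which all earlier models used in it are $\gamma_{|J|-1}$-gapped. (For $J=\emptyset$ the pattern is $U$, and $\Theta'=\Theta$.) By locality, at each $\alpha\in\Theta'$ the pattern is gapped off
$$\{x_i=0\ (i\in J),\quad x_i\ge0\ (i\notin J),\quad z=0\}.$$
This is an orthant of dimension $n-|J|$. So for each $(n+1)$-tuple in $\Theta'$, statement (F$_{n-|J|}$) gives a modification gapped at every entry of the tuple. It remains gapped for nearby tuples. By compactness of $(\Theta')^{n+1}$, finitely many modifications serve all tuples with one constant $\gamma_{|J|}$. Choose one for each array. This completes the induction.

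Let $P$ be a common period of all models, larger than all thresholds above. Given a point, let $J$ be the set of $i$ such that $|x_i-\ell j_i|<P$ for some integer $j_i\ge1$, and put $j_i=0$ for the other $i$. Define
$$U_\tau(x,z,y)=M^J_{\mathbf T}(x-\ell j,z,y),$$
where $\mathbf T$ lists the labels of the adjacent blocks. By the third condition, $U_\tau$ coincides on each ball of radius $\ell/10$ with a translate of a single model. Properties 1–3 are immediate, and 4 follows from locality. ∎

**The cavity construction.** Take any list $\alpha_0,\dots,\alpha_{m-1}\in\Theta$. It may be chosen after $\gamma$ is known. Put $L=m\ell$ and
$$\tau(q)=\{\alpha_{q_1\bmod m},\dots,\alpha_{q_n\bmod m}\}.$$
For $1\le j<m$, let $\tau_j(q)=\tau(q)$ if some $q_i\equiv j\pmod m$, and let $\tau_j(q)=\{\alpha_j\}$ otherwise. The *reference potential* $U_j=U_{\tau_j}$ is $\gamma$-gapped at $\alpha_j$.

The difference $U_\tau-U_j$ is supported in cavities $C_{j,b}$, $b\in\mathbb N^n$. Here $C_{j,b}$ consists of the points within distance $P$ both of $\mathcal O$ and of the union of the blocks with
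$$m(b_i-1)+j<q_i<mb_i+j\quad\text{for all }i.$$
These cavities satisfy the hypotheses of Lemma 4. All these potentials are $L$-periodic in $x_i$ on $x_i\ge L$. We call the index $b$ a *cell*. For $n=0$ there is just one cell.

## 5. Opening a gap in a tube

Now use coordinates $(x,t,z,y)$, with $x\in\mathbb R^n$ and $t\in\mathbb R$.

**Proposition 10.** *Assume (F$_0$), …, (F$_n$). Let $U$ be a $t$-periodic pattern, gapped off $\mathcal O\times\mathbb R_t$ at each $\alpha$ in a finite set $S$. Assume also:*

**(Z)** *Take the limit of $U$ in all $x$-directions, and impose periodic conditions in $x$ with any multiple of its period. For each $\alpha\in S$, the loop of Floquet fibres in $t$ has spectral flow zero.*

*Then some $t$-periodic pattern is an $\eta$-modification of $U$ relative to $\mathcal O\times\mathbb R_t$ and is gapped on $S$.*

The proof occupies the rest of this section.

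### Setup

Scale $t$ so that $U$ has period one. Write Floquet fibres as $A(k)=e^{-ikt}Ae^{ikt}$, acting on functions of period one in $t$. Their eigenvalues in $[-1,1]$ are uniformly Lipschitz in $k$.

Complex conjugation interchanges $(E,\theta)$ and $(E,\bar\theta)$. So we may assume that $S$ contains no two distinct conjugate parameters. Call $\alpha$ *real* if $\theta=\bar\theta$, and *complex* otherwise. Cut $[0,\pi]$ for each real $\alpha$, and $[-\pi,\pi]$ for each complex $\alpha$, into short closed *arcs* $I$. Each arc belongs to one $\alpha$.

Treat $t$ as a $y$-coordinate, and apply the cavity construction with $\Theta=S\times(\mathbb R/2\pi\mathbb Z)$. Among $\alpha_1,\dots,\alpha_{m-1}$ include one point $(\alpha,k)$ from each arc and, as separate entries, the points $(\alpha,\pi/2)$.

If $n\ge1$, consider the blocks in which every $q_i$ is congruent to the index of the separate entry $(\alpha,\pi/2)$. At the centre of each such block insert the wire of Lemma 7, built from the limit of $M_{\{(\alpha,\pi/2)\}}$ in all $x$-directions. After enlarging $P$, these wires lie inside the cavities of every arc. Call the resulting potential $\widehat U$.

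Each arc $I$ now has a reference potential $U_I$ and cavities $C_{I,b}$. Choose the arcs short and decrease $\gamma$, independently of $\ell$, so that:

- $U_I$ is $2\gamma$-gapped along $I$;
- $U$ is $2\gamma$-gapped off $\mathcal O\times\mathbb R$;
- eigenvalues in $[-1,1]$ vary by less than $\gamma/100$ along each arc.

Every later perturbation is added to $\widehat U$ and to all the $U_I$. The total norm of these perturbations will be less than $\min(\eta,\gamma/100)$.

Put $R=\ell^{2d+5}$. The letters $N,\Lambda,\nu$ stand for quantities of the forms
$$N=C\ell^d,\qquad\Lambda=\exp(C\ell^{2d+4}),\qquad\nu=e^{-cR}.$$
The constants in $\Lambda$ and $\nu$ may change from line to line. In particular $\Lambda\nu$ is again of the form $\nu$.

Let $A_{I,b}(k)$ be the operator with potential $\widehat U$ in $C_{I,b}$ and $U_I$ elsewhere. Let $A^+_{I,b}(k)$ be the operator with potential $\widehat U$ in all $C_{I,b'}$ with $|b'-b|\le R$, and $U_I$ elsewhere.

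### Step 1. A constant shift

By Lemma 4(b), the eigenvalues of $A_{I,b}$ near zero depend, up to $e^{-c\ell}$, only on $I$, $k$ and the numbers $\min(b_i,3)$. Consider the endpoint values, maxima and minima of their ordered branches on $I$. Up to that error, these form a set of $O(\ell^d)$ numbers.

Add a small constant to the potential so that all these numbers have modulus at least $\rho_0=\ell^{-d-1}$. We can also make this constant smaller in modulus than $c_0$ of Lemma 7. Since $\widehat U$ takes values in a fixed finite set, we can further ensure that
$$|\widehat U-E|\ge c\quad\text{for all energies }E\text{ occurring in }S.\tag{2}$$

The wires give the following property.

**(W)** If $n\ge1$ and all $b_i\ge1$, then for each $\alpha$ some branch of some $A_{I,b}$ takes both a value $\le-\rho_0$ and a value $\ge\rho_0$.

Indeed, a cut-off eigenfunction of the wire shows that a branch comes within $e^{-c\ell}$ of zero. Its maximum and minimum have modulus at least $\rho_0$.

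For complex $\alpha$, define the *charge* $Q(b)$ as the sum, over the arcs $I$ of $\alpha$, of the spectral flow of $A_{I,b}$ on $I$. It depends only on the numbers $\min(b_i,3)$, and
$$|Q(b)|\le C\ell^d,\qquad Q(b)=0\ \text{ if all }b_i\ge3.\tag{3}$$
For the last claim, take the limit of $\widehat U$ in all $x$-directions, with $L$-periodic conditions. For each arc this operator has one cavity, so by Lemma 4(b) its total flow is $Q(b)$. It differs from the operator in (Z) by a compactly supported potential and a small constant. Its flow is therefore zero.

All remaining perturbations have total norm less than $\rho_0/2$, so they do not change the charges.

### Step 2. Detuning nearby cavities

On a union of grid cubes approximating the $\ell/8$-neighbourhood of $C_{I,b}$, add a constant $\lambda_{I,b}$. These constants depend only on $I$ and $b\bmod100R$. Apart from this, choose them independently and uniformly in $[-c\rho_0,c\rho_0]$.

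Condition on the variables belonging to other arcs. By Lemma 4(b), the branches of $A_{I,b}$ are $e_j(k)+\lambda_{I,b}+O(e^{-c\ell})$, with fixed Lipschitz functions $e_j$. Suppose two cavities both have eigenvalues in $[-11\rho,11\rho]$ at some $k\in I$. Then $(\lambda_{I,b},\lambda_{I,b'})$ lies within $C\rho$ of one of $N^2$ Lipschitz curves. For $0<|b-b'|\le20R$, this has probability at most $CN^2\rho/\rho_0^2$.

Up to translation and errors $e^{-c\ell}$, there are $O(R^{2n})$ such pairs. So if $\rho\ll\rho_0$ is a sufficiently high fixed power of $1/\ell$, we can fix the constants to achieve:

**(D)** For $k\in I$ and $0<|b-b'|\le20R$, the operators $A_{I,b}(k)$ and $A_{I,b'}(k)$ do not both have eigenvalues in $[-10\rho,10\rho]$.

Call $b$ *active at $k\in I$* if the present $A_{I,b}(k)$ has an eigenvalue in $[-\rho,\rho]$. This notion is now fixed. The remaining perturbations have total norm less than $\rho/10$.

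The perturbations in Steps 3 and 4 will be $100RL$-periodic in $x$. We therefore make all definitions only for $b\in[0,200R)^n$. For other cells, reduce each large coordinate modulo $100R$ into $[100R,200R)$, and define activity, $A^+_{I,b}$ and its eigenfunctions by translation. In every case, the potential of $A^+_{I,b}$ is the actual potential within $R-C$ cells of $b$.

Suppose $b$ is active at $k$. Apply Lemma 4(c) to the other cavities of $A^+_{I,b}(k)$. It shows that a normalized eigenfunction with eigenvalue in $[-4\rho,4\rho]$ satisfies
$$\|1_{\{\operatorname{dist}(\cdot,C_{I,b})\ge r\}}\phi\|\le e^{-cr}\qquad(r\ge C\ell).\tag{4}$$
By (E) there are at most $N$ such eigenvalues. Also $\|\phi\|_\infty\ge c\ell^{-d/2}$, and the maximum is attained within $C\ell$ of the cavity.

If one of these eigenvalues has modulus at most $\rho/20$, then Lemma 4(b) and Step 1 give:
$$b\text{ is active within }c\rho\text{ of }k,\qquad\operatorname{dist}(k,\partial I)\ge c\rho.\tag{5}$$

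### Step 3. Simple transversal crossings

We arrange the following for some $\sigma$ with $1/\Lambda\le\sigma\ll\rho$.

**(S)** If $b$ is active at $k$, every eigenvalue $\lambda\in[-\sigma,\sigma]$ of $A^+_{I,b}(k)$ is simple, lies at distance at least $4\sigma$ from the rest of the spectrum, and satisfies $|\partial_k\lambda|\ge\sigma$.

Let $s$ be a sufficiently high fixed power of $1/\ell$. Take $h$ as in Lemma 5, finer than the grids used so far. Let $w_1,\dots,w_N$ be independent random step functions, $100RL$-periodic in $x$, with independent uniform values in $[-1,1]$ on the $h$-cubes in $|z|\le C\ell$. In round $i$ we add $s^{3i}w_i$.

Fix $I,b,k$ with $b$ active. Choose a group of consecutive eigenvalues in $[-3\rho,3\rho]$ that contains all those in $[-2\rho,2\rho]$ and is separated from the other eigenvalues by $2s$. We split this group into clusters. Round $i$ will create a gap of size at least $2s^{3i+1}$, and later rounds leave at least half of that gap.

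Before round $i$, the clusters are thus separated by $s^{3i-2}$. Take a cluster with more than one element. If it has an internal gap of size $3s^{3i}$, that gap survives and splits it. Otherwise its new eigenvalues agree with those of the compression to its spectral subspace, up to
$$Cs^{6i}/s^{3i-2}=Cs^{3i+2}.$$
By Lemma 5 and (4), the difference of two diagonal entries of this compression, in a suitable basis, is an affine function of one random variable with slope at least $c\ell^{-d}s^{3i}$. Except with conditional probability $CN\ell^ds$, this difference exceeds $3Ns^{3i+1}$ in modulus. The required gap then appears.

Put $\sigma_0=s^{3N+1}$. After $N$ rounds, all eigenvalues in $[-\rho,\rho]$ are simple and $\sigma_0$-isolated, except with probability $C\ell^{3d}s$. By Fubini's theorem we can fix the $w_i$ so that the exceptional $k$ have measure at most $s^{1/2}$, summed over all $I$ and $b\in[0,200R)^n$.

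Cut the arcs into intervals of length comparable to $\sigma_0^2$. On each interval, consider the branches that meet $[-\rho/20,\rho/20]$ at an active point. By (5), $b$ is then active on the whole interval. Call such a piece of a branch *bad* in either of two cases.

- Every point of the interval is exceptional. There are at most $CNs^{1/2}\sigma_0^{-2}$ such pieces, each with range of length $O(\sigma_0^2)$.
- Some point is not exceptional, and $|\partial_k\lambda|\le s$ somewhere. The branch is then $\sigma_0/2$-isolated throughout, so $|\partial_k^2\lambda|\le C/\sigma_0$. Its range has length $O(s\sigma_0^2)$.

The $s\sigma_0^2$-neighbourhood of the union of the bad ranges has measure at most $CN(s^{1/2}+R^ns)<\rho/100$. Subtract from the potential a constant in $[-\rho/100,\rho/100]$ outside this neighbourhood. Then (S) holds with $\sigma=s\sigma_0^2\ge\exp(-C\ell^d\log\ell)$.

**Modes.** A *mode* $a$ is a triple $(I,b,\kappa_a)$ such that $b$ is active at $\kappa_a\in I$ and $A^+_{I,b}(\kappa_a)$ has a kernel. Let $\phi_a$ be a unit vector in this kernel. Let $v_a=\partial_k\lambda$ be the *velocity* of the mode.

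By (S) and (5), an eigenvalue $\lambda$ as in (S) is monotone until it vanishes at a mode, and this happens within distance $|\lambda|/\sigma$ of $k$.

For real $\alpha$ we also introduce the conjugate modes $\bar a$, with data $-\kappa_a,\bar\phi_a,-v_a$. By (D), (S) and (5), distinct modes of the same $\alpha$ whose cells are within $20R$ of each other satisfy
$$\operatorname{dist}(\kappa_a-\kappa_{a'},2\pi\mathbb Z)\ge1/\Lambda.\tag{6}$$
In particular, each cell has at most $\Lambda$ modes.

### Step 4. Removing resonances

Let $a,a'$ be modes of one parameter and $e,e'$ modes of one parameter, possibly the same. Assume all four cells are within $2R$ of each other. Consider
$$F=\kappa_a-\kappa_{a'}-\kappa_e+\kappa_{e'}.$$
Call $F$ *nontrivial* if it does not cancel formally using only $\kappa_{\bar a}=-\kappa_a$. We arrange that
$$\operatorname{dist}(F,2\pi\mathbb Z)\ge1/\Lambda\quad\text{for every nontrivial }F.\tag{7}$$

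Consider perturbations $w$ that are $100RL$-periodic in $x$, with $\|w\|_\infty\le\sigma^4$. They preserve (S) with $\sigma/2$ in place of $\sigma$, and they neither create nor destroy modes. By simple-eigenvalue perturbation theory and the implicit function theorem, $\kappa_a$ and
$$u_a=|v_a|^{-1/2}e^{i\kappa_at}\phi_a$$
depend smoothly on $w$. Their derivatives up to order three are bounded by $\Lambda$, locally in $L^2$ in the case of $u_a$. Moreover
$$d\kappa_a[W]=-\operatorname{sgn}(v_a)\int W|u_a|^2.\tag{8}$$

Write a nontrivial $F$ as $\sum_jn_j\kappa_{a_j}$, with at most four distinct unconjugated modes and nonzero integers $n_j$. Take a ball $D$ of fixed small radius inside an $h$-cube within $C\ell$ of the cavity of $a_1$. On $D$ the potential is constant, and (2) still holds. Suppose that at $w=0$,
$$|d^2F[W,W']|\le\delta$$
for all real continuous $W,W'$ of norm at most one, supported in $D$ and extended periodically.

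By (4), the modes more than $R/4$ cells from $a_1$ contribute $O(\nu)$ to (8). So do the other $x$-periodic copies of $D$. This holds for all admissible $w$, so by interpolation their contribution to $d^2F$ is also $O(\nu)$.

The remaining $u_{a_j}$ solve the actual Schrödinger equation near $D$, at no more than two energies. Differentiate (8), and apply Lemma 6 to the functions $u_{a_j}/\Lambda$ with $c_j=n_j\operatorname{sgn}v_{a_j}$. For the kernel $K$ belonging to the energy of $a_1$ we get
$$|K|\le\Lambda(\delta+\nu)^c\quad\text{on }D'\times D'.$$
By (U1), a bound of the same form holds when the first variable is translated by a sum of at most seven generators of the $(t,y)$-lattice.

In its first variable, $K$ is a sum of at most eight Bloch waves, namely multiples of the $u_{a_j}$ and the $\bar u_{a_j}$. The character of $u_{a_1}$ differs from each of the other characters $\chi$ by at least $1/\Lambda$ on some generator $g$. This follows from (6) and the absence of distinct conjugate parameters in $S$. Let $T_g$ be translation by $g$. Apply the product of the operators $T_g-\chi(g)$ to eliminate the other waves, and then set $p=p'$. We obtain
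$$\sup_{D'}|u_{a_1}|^2\le\Lambda(\delta+\nu)^c.$$
By (U2), the left side is at least $e^{-C\ell^2}$. Hence $\delta\ge1/\Lambda$. By polarization, there is $W_F$ with $|W_F|\le1$ and $|d^2F[W_F,W_F]|\ge1/\Lambda$.

Up to translation there are at most $\Lambda$ expressions $F$. Put $w=\sum_Ft_FW_F$, with the $t_F$ independent and uniform in $[-t_0,t_0]$. The third-derivative bound lets us choose $t_0\ge1/\Lambda$ so that $|\partial_{t_F}^2F|\ge1/\Lambda$ on the whole cube of values. The one-variable sublevel estimate then gives
$$\mathbb P\{\operatorname{dist}(F,2\pi\mathbb Z)\le\delta'\}\le\Lambda\sqrt{\delta'}.$$
A union bound yields a perturbation satisfying (7). Fix it.

### Step 5. Pairing the modes

We pair each mode $a$ with a mode $a'$ of the same parameter, so that $v_av_{a'}<0$ and their cells are within $2\ell^{d+1}$ of each other. For real $\alpha$, take $a'=\bar a$. Now let $\alpha$ be complex.

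Consider the open set of $k\in I$ at which the present $A_{I,b}(k)$ has an eigenvalue in $(-\rho/2,\rho/2)$. It avoids $\partial I$, it contains all modes of $(I,b)$, and $b$ is active on it. On each of its components, (D) and Lemma 4(b) match the branches of $A_{I,b}$ and $A^+_{I,b}$ near zero. Consequently
$$\sum_{\text{modes of }\alpha\text{ in cell }b}\operatorname{sgn}v_a=Q(b).$$
For $n=0$, (3) now gives the pairing. For $n\ge1$, the same matching of branches and (W) show that every cell with all $b_i\ge1$ contains a mode.

Group the cells into boxes of side $G=\ell^{d+1}$, indexed by $B\in\mathbb N^n$. Let $Q(B)$ be the total charge of a box. By (3), $|Q(B)|\le CG^n/\ell$, and $Q(B)=0$ if all $B_i\ge1$. Each box contains at least $(G-1)^n$ modes. Hence it contains at least $G^n/4$ modes with each sign of velocity.

Define a current along the edge from $B$ to $B+e_i$ by
$$J_i(B)=\begin{cases}Q(B_1,\dots,B_{i-1},0,B_{i+1},\dots,B_n)&\text{if }B_1,\dots,B_{i-1}\ge1,\\0&\text{otherwise.}\end{cases}$$
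Since $J_i$ does not depend on $B_i$, the net current leaving $B$ is $\sum_{i:B_i=0}J_i(B)=Q(B)$.

If $J_i(B)>0$, pair that many modes of positive velocity in $B$ with modes of negative velocity in $B+e_i$. If $J_i(B)<0$, do the same with the signs reversed. For large $\ell$ there are enough modes. Each box is left with equally many modes of the two signs, and we pair these within the box.

Make all these choices in lexicographic order. The pairing is then eventually periodic in every $x$-direction.

### Step 6. The modulation

Let $\chi_b$ be translates of a smooth cutoff, equal to one within $R/4$ cells of $b$ and zero beyond $R/3$ cells. Replace each $\phi_a$ by the normalization of $\chi_b\phi_a$. Move the finitely many values $\kappa_a$ by at most $\nu$ into $2\pi\mathbb Q$, keeping $\kappa_{\bar a}=-\kappa_a$.

Let $A$ be the full operator at the parameter of $a$, including all perturbations so far. Then
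$$\|A(\kappa_a)\phi_a\|\le\nu,\qquad\langle\phi_a,\partial_kA(\kappa_a)\phi_a\rangle=v_a+O(\nu).\tag{9}$$

Summing over all pairs for all parameters, define
$$W=\sum_{\{a,a'\}}2\operatorname{Re}\big(e^{i(\kappa_a-\kappa_{a'})t}\phi_a\bar\phi_{a'}\big).$$
This function has the prescribed $y$-periods and is periodic in $t$. It is a uniform limit of patterns, and $|W|\le\Lambda$.

By (E), $|\phi_a|\ge c\ell^{-d/2}$ on a ball of fixed radius. This ball is within $C\ell^{d+2}$ of a maximum point of $|\phi_{a'}|$. So (U2) and (E) give
$$g_a:=\int|\phi_a|^2|\phi_{a'}|^2\ge1/\Lambda.\tag{10}$$

Let $\delta=\exp(-C'\ell^{2d+4})$ and $\beta=\delta^2$. Here $C'$ is large compared with the constants in every $\Lambda$ below, and those constants do not depend on $C'$. Fix $\alpha\in S$. We claim that $A+\beta W$ is invertible.

Write $\hat u(k)$ for the Floquet transform in $t$. For a family $f=(f_a)$ with $f_a\in L^2(-\delta,\delta)$, indexed by the modes of $\alpha$, put
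$$\widehat{Tf}(k)=\sum_af_a(k-\kappa_a)\phi_a .$$
By (6), two distinct modes have disjoint spatial supports or disjoint $k$-windows. So $T$ is an isometry.

*Approximate solutions lie near the range of $T$.* We show that
$$\|u-TT^*u\|\le\Lambda\big(\delta^{-1}\|Au\|+\delta\|u\|\big).\tag{11}$$
Work in one fibre $k\in I$. For real $\alpha$, negative $k$ are handled by conjugation. Replace the potential by $U_I$ in all active cavities. By Lemma 4(c), the resulting operator is invertible. The resolvent identity shows that, beyond $R/10$ cells from the active cavities, $\hat u$ has norm at most $\Lambda\|A(k)\hat u\|+\nu\|\hat u\|$. By interior elliptic estimates, the same bound holds for
$$\Big(\sum_{b\text{ active}}\|A^+_{I,b}(k)\chi_b\hat u\|^2\Big)^{1/2}.$$

If no mode of an active $b$ is within $\delta$ of $k$, then (S) gives $\|A^+_{I,b}(k)^{-1}\|\le\Lambda/\delta$. Otherwise there is exactly one such mode $a$. The corresponding eigenfunction at $k$ is $\phi_a+O(\Lambda\delta)$, and on its orthogonal complement the inverse has norm at most $\Lambda$. Summing over $b$ and integrating over $k$ proves (11).

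*The compressed modulation.* The two conjugate terms of $W$ belonging to $\{a,a'\}$ shift the quasimomentum by $\pm(\kappa_a-\kappa_{a'})$. They involve only modes whose supports meet that of $\phi_a$. By (7), they connect two windows only if the associated $F$ cancels formally. This happens only for the windows of $a$ and $a'$ themselves. Therefore
$$(T^*WTf)_a=g_af_{a'}.$$

*Conclusion.* Suppose $\|u\|=1$ and $\|(A+\beta W)u\|\le\beta\delta$. Put $f=T^*u$ and $r=u-Tf$. Then $\|Au\|\le\Lambda\delta^2$, so $\|r\|\le\Lambda\delta$ by (11).

The operator $A(k)$ is a quadratic polynomial in $k$. For $|\xi|\le\delta$, (9) therefore gives
$$(T^*Au)_a(\xi)=v_a\xi f_a(\xi)+O(|\xi|)\,\|1_a\hat r\|+O(|\xi|\delta+\nu)\,\|1_a\hat u\|.$$
Here $1_a$ is the indicator of the support of $\phi_a$, and the transforms are evaluated at $\kappa_a+\xi$. Also $\|\beta T^*Wr\|\le\beta\Lambda\delta$.

On each pair, the main part of $T^*(A+\beta W)u$ is thus the following matrix applied to $(f_a,f_{a'})$:
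$$\begin{pmatrix}v_a\xi&\beta g_a\\ \beta g_a&v_{a'}\xi\end{pmatrix}.$$
The velocities have opposite signs, so its determinant is $-|v_av_{a'}|\xi^2-\beta^2g_a^2$. By (S) and (10), its inverse has norm at most $\Lambda/(|\xi|+\beta)$. Apply this inverse and take $L^2$ norms:
$$\|f\|\le\Lambda\big(\|r\|+\delta+\nu/\beta\big)\le\Lambda\delta.$$
Then $1\le\|f\|+\|r\|\le\Lambda\delta<1$, a contradiction.

So the self-adjoint operator $A+\beta W$ is invertible for each $\alpha\in S$. Fix one sufficiently large $\ell$. Truncating the sum of all the perturbations completes the proof of Proposition 10. ∎

## 6. Proofs of the theorems

### Proof of Theorem 3

We have proved (F$_0$). Assume (F$_0$), …, (F$_n$), and let $U$ be gapped on $S$ off the $(n+1)$-dimensional orthant $\{x\ge0,\ t\ge0,\ z=0\}$.

Let $U_+$ be the limit of $U$ in direction $t$. It is gapped off $\mathcal O\times\mathbb R_t$. It satisfies (Z): apply Lemma 8 to the limit of $U$ in all $x$-directions, with periodic conditions in $x$. Proposition 10 gives a gapped modification $U_+'$ of $U_+$.

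Let $U'$ equal $U'_+$ for $t\ge P$ and $U$ for $t<P$, with $P$ large. This pattern is a modification of $U$. By locality, it is gapped off $\{x\ge0,\ t=0,\ z=0\}$. Apply (F$_n$), counting $t$ among the $z$-coordinates. This proves (F$_{n+1}$). ∎

For the remaining proofs take $n=d$, so that a parameter is just an energy in $\Sigma$. Put
$$U=V_0\ \text{ on }\mathcal O,\qquad U=E_0+1\ \text{ elsewhere}.$$
This pattern is gapped off $\mathcal O$, uniformly on $\Sigma$. If a pattern is an $\varepsilon$-modification of $U$, its limit $\widetilde U$ in all $d$ directions is periodic and satisfies $\|\widetilde U-V\|_\infty\le3\varepsilon$.

Mollifying $\widetilde U-V$ gives continuous periodic potentials within $3\varepsilon$ of $V$. They converge to $\widetilde U$ in $L^p$ of a period cell for every finite $p$. The corresponding operators therefore converge in the norm resolvent sense.

### Proof of Theorem 2

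Take $E_0>\max_jE_j$. Take $\varepsilon$ so small that every $E_j\notin\sigma(H_V)$ is farther than $3\varepsilon$ from $\sigma(H_V)$. Apply (F$_d$) to the other $E_j$, pass to the limit $\widetilde U$, and mollify. ∎

### Proof of Theorem 1

For $j\ge1$, let $\mathcal G_j$ be the set of $V\in\mathrm{LP}(\mathbb R^d)$ such that $\sigma(H_V)\cap[-j,j]$ is covered by finitely many open intervals $J$ with $\sum|J|^{1/j}<1/j$. This condition is stable under small perturbations in the norm resolvent sense. In particular, $\mathcal G_j$ is open.

To prove density, start with a continuous periodic $V$, and take $E_0=j+3$. Apply Lemma 9 to the above $U$, with $\Theta=\Sigma$ and $\eta=\varepsilon$. Perform the cavity construction with $\alpha_1,\dots,\alpha_{m-1}$ a $\gamma/4$-net of $\Sigma$. Pass to the limit in all directions, both in $U_\tau$ and in the reference potentials. Call the limit of $U_\tau$ again $\widetilde U$.

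For each reference potential, the cavities are now translates of one another. By Lemma 4(a) and (c), $\sigma(H_{\widetilde U})\cap\Sigma$ is covered by $C\ell^d$ intervals of length $2e^{-c_1\ell}$.

The rest of $\sigma(H_{\widetilde U})\cap[-j,j]$ lies within $3\varepsilon$ of $\Sigma$. If $\Sigma$ has $p$ components, this part is covered by $2p$ intervals of length $3\varepsilon$. For the combined cover,
$$\sum|J|^{1/j}\le2p(3\varepsilon)^{1/j}+C\ell^de^{-c_1\ell/j}.$$
The number $p$ does not depend on $\varepsilon$. Choose first $\varepsilon$ small and then $\ell$ large, so that the right side is less than $1/j$. Enlarge the intervals slightly and mollify. This produces an element of $\mathcal G_j$ within $3\varepsilon$ of $V$.

By Baire's theorem, $\bigcap_j\mathcal G_j$ is a dense $G_\delta$. For each of its elements, the spectrum has zero Hausdorff dimension. It is therefore nowhere dense and supports no absolutely continuous spectral measure.

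The set of potentials for which $H_V$ has no eigenvalues is a $G_\delta$ by Simon's theorem [S]. It is dense, because bounded periodic potentials have no eigenvalues by Thomas's theorem (see [Ku]). On the intersection of these two dense $G_\delta$ sets, the spectrum is purely singular continuous and has no isolated points. ∎

## References

[A] A. Avila, On the spectrum and Lyapunov exponent of limit periodic Schrödinger operators, *Comm. Math. Phys.* 288 (2009).

[AS] J. Avron, B. Simon, Almost periodic Schrödinger operators I. Limit periodic potentials, *Comm. Math. Phys.* 82 (1981).

[BK] J. Bourgain, C. Kenig, On localization in the continuous Anderson–Bernoulli model in higher dimension, *Invent. Math.* 161 (2005).

[BW] J. Block, S. Weinberger, Aperiodic tilings, positive scalar curvature, and amenability of spaces, *J. Amer. Math. Soc.* 5 (1992).

[DE] A. Dietlein, A. Elgart, Level spacing and Poisson statistics for continuum random Schrödinger operators, *J. Eur. Math. Soc.* 23 (2021).

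[DFG1] D. Damanik, J. Fillman, A. Gorodetski, Multidimensional almost-periodic Schrödinger operators with Cantor spectrum, arXiv:1809.02720.

[DFG2] D. Damanik, J. Fillman, A. Gorodetski, Multidimensional Schrödinger operators whose spectrum features a half-line and a Cantor set, arXiv:2001.03875.

[DFL] D. Damanik, J. Fillman, M. Lukic, Limit-periodic continuum Schrödinger operators with zero measure Cantor spectrum, *J. Spectr. Theory* 7 (2017).

[HLQZ] B. Helffer, Q. Liu, Y. Qu, Q. Zhou, Cantor spectrum for multidimensional quasi-periodic Schrödinger operators, arXiv:2506.03577.

[HS] B. Helffer, J. Sjöstrand, Multiple wells in the semi-classical limit I, *Comm. Partial Differential Equations* 9 (1984).

[KaPS] I. Kachkovskiy, L. Parnovski, R. Shterenberg, Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators, arXiv:2610.00733.

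[KL] Yu. Karpeshina, Y.-R. Lee, Spectral properties of a limit-periodic Schrödinger operator in dimension two, *J. Anal. Math.* 120 (2013).

[KML] C. Kane, R. Mukhopadhyay, T. Lubensky, Fractional quantum Hall effect in an array of quantum wires, *Phys. Rev. Lett.* 88 (2002).

[KPS] Yu. Karpeshina, L. Parnovski, R. Shterenberg, Bethe–Sommerfeld conjecture and absolutely continuous spectrum of multi-dimensional quasi-periodic Schrödinger operators, arXiv:2010.05881.

[Ku] P. Kuchment, An overview of periodic elliptic operators, *Bull. Amer. Math. Soc.* 53 (2016).

[M] J. Moser, An example of a Schrödinger equation with almost periodic potential and nowhere dense spectrum, *Comment. Math. Helv.* 56 (1981).

[P] L. Parnovski, Bethe–Sommerfeld conjecture, *Ann. Henri Poincaré* 9 (2008).

[S] B. Simon, Operators with singular continuous spectrum I. General operators, *Ann. of Math.* 141 (1995).
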